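\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Sht}{\mathrm{Sht}}\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\End}{\mathrm{End}}
\newcommand{\cre}{\mathrm{cr}}\newcommand{\an}{\mathrm{an}}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathscr H}\newcommand{\sL}{\mathscr L}
\newcommand{\bF}{\mathbf F}\newcommand{\bH}{\mathbf H}\newcommand{\bS}{\mathbf S}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}\newcommand{\pp}{\mathsf p}
\newcommand{\PP}{\mathbb P}\newcommand{\kbar}{\overline k}\newcommand{\ha}{\frac12}
\newtheorem{thm}{Theorem}[section]\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}\newtheorem{cor}[thm]{Corollary}
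\numberwithin{equation}{section}

\begin{document}
\title{Shtukas and the leading term of $L$-functions in the Chow group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yun and Zhang expressed the $r$-th central derivative of a base change $L$-function for $\mathrm{PGL}_2$ over a function field as the self-intersection of a cohomology class on a moduli stack of Shtukas. For representations of nontrivial square-free level we strengthen their formula in two steps.
\begin{enumerate}
\item For all $r$, we prove it for an algebraic cycle on the $r$-th power of a projective surface. The only new constant is the usual modular degree.
\item For the leading coefficient, we replace the equality of numbers by an equality of cycles modulo rational equivalence.
\end{enumerate}
The second step rests on a Stickelberger relation in the Chow ring of Shtukas. It also shows that elliptic surfaces over finite fields of odd characteristic have finite-dimensional motives and satisfy Parshin's conjecture.
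\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Fix $k=\mathbb F_q$ with $q$ odd, and a smooth projective geometrically connected curve $X/k$ of genus $g$ with function field $F$. Let $\pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_2(\mathbb A_F)$ of square-free level $\Sigma$. Let $X'\to X$ be a geometrically connected double cover whose branch locus $R$ avoids $\Sigma$. Write $F'$ for its function field, $\eta$ for its quadratic character, and $\Sigma_\infty\subset\Sigma$ for the set of inert places.

For $r\equiv\#\Sigma_\infty \bmod 2$, Yun and Zhang construct a smooth $2r$-dimensional stack $\Sht^r$ over $X^r_{\kbar}$, and proper $r$-dimensional Heegner--Drinfeld cycles $\cZ^\mu$ on its base change $\Sht'^r$ to $X'^r$. The index $\mu$ consists of $r$ signs and a binary choice at each place of $\Sigma$. Their main theorem \cite[Theorem 1.2]{YZ} is
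\begin{equation}\label{YZ}
c_r\,\varepsilon_-\,\sL^{(r_+,r_-)}_{F'/F}(\pi)=(Z^\mu_\pi,Z^{\mu'}_\pi),\qquad
c_r=\frac{q^{2-2g+\deg R/2-\deg\Sigma}}{2(-\log q)^rL(\pi,\mathrm{Ad},1)}.
\end{equation}
The notation is as follows.
\begin{itemize}
\item $\sL^{(r_+,r_-)}_{F'/F}(\pi)$ is the value at $0$ of $\partial_{s_1}^{r_+}\partial_{s_2}^{r_-}$ applied to the product of normalized $L$-functions $\sL(\pi,\ha+s_1+s_2)\sL(\pi\otimes\eta,\ha+s_1-s_2)$.
\item $r_+$ and $r_-$ count the signs at which $\mu,\mu'$ agree and differ. The sign $\varepsilon_-$ is the product of the Atkin--Lehner signs of $\pi\otimes\eta$ at the places where they differ.
\item $Z^\mu_\pi\in H^{2r}_c(\Sht'^r)$ is the class of $h*\cZ^\mu$, for a Hecke operator $h$ projecting onto the $\pi$-part. Such an $h$ exists by \cite[Theorem 1.1]{YZ}.
\end{itemize}

Thus \eqref{YZ} computes one numerical invariant of a class on a stack that is usually of infinite type. Our aim is an identity between algebraic cycles on a projective variety. We assume throughout that
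\[\Sigma\neq\varnothing.\]
Cohomology and Chow groups have coefficients in $\Lambda=\overline{\mathbb Q}_\ell$.

\subsubsection{The motive}
Let $\rho$ be the rank two local system on $U=X-\Sigma$ attached to $\pi$, with $\det\rho=\Lambda(-1)$. Choose a smooth projective curve $C/F$ with good reduction on $U$, and an embedding $\rho\subset H^1(C_{\overline F})$ on which the cup product is nondegenerate. A Drinfeld modular curve will always do \cite{Dr1}. If $\pi$ comes from an elliptic curve $E$, take $C=E$.

Let $\cC\to X$ be a regular projective model, smooth over $U$, and put $\cC'=\cC\times_XX'$. In \S\ref{s:mot} we cut out of the surface $\cC'$ a self-dual Chow motive $M$ with realization $W=H^1(X'_{\kbar},j_*\rho)(1)$. Its Frobenius $\bF$ satisfies $L(\pi_{F'},\ha+s)=\det(1-q^{-s}\bF\mid W)$. Our first result is a spectral decomposition modulo rational equivalence.

\begin{thm}\label{th:fin}
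The Chow motive $M$ is finite-dimensional: $\wedge^{n}M=0$ for $n>\dim W$. Moreover $M=\bigoplus_\alpha M_\alpha$, where $\alpha$ runs over the eigenvalues of $\bF$ on $W$ and $\bF-\alpha$ is nilpotent on $M_\alpha$.
\end{thm}

\subsubsection{The modular parametrization}
We will see that the $\pi$-part of the middle cohomology of the generic fiber of $\Sht^r$ admits an isomorphism $\varphi_r$ onto $\rho^{\boxtimes r}\subset H^r(C^r)$. The first member $\varphi$ of this family ($r=0$ or $1$) is unique up to a scalar, and it determines the others by the rule \eqref{norm}. Define $\deg\varphi\in\Lambda^\times$ by
\[(\varphi a,\varphi b)=\deg\varphi\cdot(a,b).\]
If $\varphi$ is induced by a morphism from the curve $\Sht^1$ to $E$, this is the degree of the morphism. For $r=0$, $\varphi$ is a newform and $\deg\varphi$ is its Petersson norm.

\subsubsection{Main result}
\begin{thm}[Main result, all derivatives]\label{th:num}
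For every $r\equiv\#\Sigma_\infty\bmod2$, the map $\varphi_r$ is induced by a correspondence $\Phi_r$ from $\Sht^r$ to $\cC^r$ over $X^r$. The cycles $P^\mu=\Phi_r(h*\cZ^\mu)\in\Ch^r(\cC'^r)$ lie in the summand $M^{\otimes r}$ and satisfy
\[c_r\,\varepsilon_-\,\sL^{(r_+,r_-)}_{F'/F}(\pi)=\frac{(P^\mu,P^{\mu'})_{\cC'^r}}{\deg\varphi}.\]
\end{thm}

\begin{thm}[Main result, leading term]\label{th:chow}
Let $r=\mathrm{ord}_{s=1/2}L(\pi_{F'},s)$, and let $P=P^\mu$ for a $\mu$ whose $r$ signs are $+1$. Let $e\in\Ch^{2r}(\cC'^r\times\cC'^r)$ be the projector onto $\wedge^rM_1$. Then $P-eP$ is numerically trivial, and
\begin{equation}\label{main}
eP\times eP=\deg\varphi\cdot c_r\,\sL^{(r)}(\pi_{F'},\tfrac12)\cdot e\qquad\text{in }\Ch^{2r}(\cC'^r\times\cC'^r).
\end{equation}
In particular $eP:\mathbf 1\to\wedge^rM_1$ is an isomorphism of Chow motives.
\end{thm}

Intersecting \eqref{main} with the diagonal gives back the numerical formula for the leading term. We assume neither the Tate conjecture nor the semisimplicity of $\bF$.

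\subsection{What's new}
\subsubsection{} Bieker \cite{Bi} extended \eqref{YZ} to deeper level, and Qiu \cite{Qi} treated $r=1$ with arbitrary ramification. Liu and Wang \cite{LiW} study analogues in higher rank. All these results are identities of numbers.

The problem of relating $\Sht^r$ to powers of a surface is raised in \cite[\S1.3.2]{YZ}. Logan and Weinstein \cite{LoW} conjectured the existence of correspondences like $\Phi_r$, gave examples, and proposed applying them to Heegner--Drinfeld cycles. Here such correspondences are a tool. We construct those we need, without the proper supports required in \cite{LoW}. Their existence alone gives neither main result. Theorem \ref{th:num} also needs multiplicity one and control of the bad fibers. Theorem \ref{th:chow} needs a source of rational equivalences.

\subsubsection{} That source is Proposition \ref{p:stick}. The space of homomorphisms of large degree between two Shtukas is the zero locus of a section of a vector bundle. It is also, generically, a sum of Hecke operators, partial Frobenii and permutations of the legs. Comparing the two descriptions gives a relation in the spirit of the function field Stickelberger theorem in rank one (see \cite{An}). To use it we need proper moduli stacks, which we reach by going up a class field tower.

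The $\Phi_r$ are built from a cycle version of the theta kernel on $\mathrm{SL}_2^3$ that underlies Shimizu's lifting. The construction draws on the geometric Weil representation \cite{GH,Ly,IT} and on Thomas's form of the Maslov index \cite{Th}. Unlike the higher theta series of \cite{FYZ}, it has legs on both members of the dual pair. The relations of \S\ref{ss:cliff} and their use are due to Yun and Zhang; see \cite[\S1.3.1]{YZ} and the account in \cite{LiW}.

\subsubsection{} We do not treat $\Sigma=\varnothing$, and the identity of cycles is proved only for the leading term. We also do not prove \cite[Conjecture 1.6]{YZ}, which includes the semisimplicity of $\bF$ at the eigenvalue $1$. The first assertion of Theorem \ref{th:chow} is its analogue for numerical equivalence.

\subsection{Arithmetic applications}
\begin{cor}\label{cor}
\begin{enumerate}
\item Every smooth projective elliptic surface $\mathcal E$ with a section over a finite field of odd characteristic has a finite-dimensional Chow motive, and $K_i(\mathcal E)\otimes\mathbb Q=0$ for all $i>0$.
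\item In Theorem \ref{th:chow}, suppose that $C=E$ and that $x_1,\dots,x_r\in E(F')$ are independent. Then $eP$ is rationally equivalent to a nonzero multiple of $e(x_1\times\dots\times x_r)$.
\end{enumerate}
\end{cor}

\subsection{Notations}
Varieties and stacks are base changed to $\kbar$, and Tate twists are usually dropped. For a $k$-scheme $S$, $\tau$ denotes pullback by the Frobenius of $S$. We write $\sH$ for the spherical Hecke algebra away from a finite set of places containing $\Sigma$, $h_D$ for its basis indexed by effective divisors, and $\fm$ for the maximal ideal of $\pi$. The monodromy of $\rho$ at $\Sigma$ is unipotent and nontrivial, so its geometric monodromy group is $\mathrm{SL}_2$.

We use the following facts from \cite{Ki} and \cite[\S9]{AK}. Motives of curves are finite-dimensional, and this property passes to sums, tensor products and summands. In a rigid $\Lambda$-linear tensor category with $\End(\mathbf 1)=\Lambda$, the numerically trivial endomorphisms of a finite-dimensional object form a nilpotent ideal. In particular a finite-dimensional motive with zero cohomology is zero, and each endomorphism of a finite-dimensional motive satisfies a nonzero polynomial.

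\section{The motive of $\pi$}\label{s:mot}

By Zarhin's theorem \cite{Za}, the orthogonal projector $H^1(C_{\overline F})\to\rho$ comes from a symmetric idempotent $\pp_F$ of the motive $h^1(C)$. Let $f:\cC\to X$ be the structure map.

\begin{lem}\label{l:p}
The class $\pp_F$ extends to a symmetric idempotent $\pp\in\Ch_2(\cC\times_X\cC)$, defined over $k$, with the following properties.
\begin{enumerate}
\item It annihilates the classes in $\Ch_2(\cC\times_X\cC)$ that vanish generically, and $\pp Rf_*\Lambda=j_*\rho[-1]$.
\item The restriction $\pp^{\otimes n}\Ch(\cC^n)\to\Ch(\cC_U^n)$ is injective for all $n$.
\item The relative Chow motive $A=(\cC_U,\pp)$ over $U$ is finite-dimensional.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The classes that vanish generically are spanned by the products $Y\times Y'$ of components of one fiber. By Zariski's lemma, the radical of the intersection form on $H_2(\cC_x)$ is spanned by specializations of components of $C_{\overline F}$. Choose complements to these radicals, Galois equivariantly. Let $\delta$ be the sum of the corresponding projectors, a combination of the $Y\times Y'$.

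Put $\pp_1=(1-\delta)\overline{\pp_F}(1-\delta)$, where the bar denotes a symmetric closure. Then $\pp_1$ kills every $H_2(\cC_x)$, hence every $Y\times Y'$. So $\pp_1(\pp_1^2-\pp_1)=0$, and $\pp=\pp_1^2$ is idempotent. It kills $R^2f_*\Lambda$. Since $R^0f_*\Lambda$ and $R^1f_*\Lambda$ are middle extensions, (1) follows.

(2) Let $Y$ be the normalization of a component of a fiber $\cC_x$ with $x\in\Sigma(\kbar)$. By the localization sequence, it suffices to show that the composite of $Y\to\cC_x$ with $\pp$ vanishes in $\Ch_1(Y\times\cC_x)$. Jacobians have only torsion points over $\kbar$, so this group injects into homology. Now $\pp H^*(\cC_x)=(j_*\rho)_x$ sits in degree one and has weight zero. Hence it maps to zero in $H^*(Y)$.

(3) The projector of $\mathrm{Sym}^3A$ vanishes generically, so it is supported on finitely many fibers. Such a class has square zero, because the fibers have trivial normal bundles. Hence the projector is zero.
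\end{proof}

We put $M(X)=(\cC,\pp)(1)$ and let $\bF$ be $q^{-1}$ times pullback by Frobenius. Then ${}^t\bF=\bF^{-1}$. The construction applies to any finite separable cover $X_1\to X$, with a regular model dominating $\cC$. By (1), pullback and pushforward make $M(X)$ a summand of $M(X_1)$. The motive of the introduction is $M=M(X')$.

\section{Shtukas with Iwahori level structures}\label{s:sht}

In this section we determine the $\pi$-part of the cohomology of the fibers of $\Sht^r$. We temporarily allow the level to be any subset $\Sigma_1\subset\Sigma$, and put $U_1=X-\Sigma_1$.

\subsection{The moduli stacks}\label{ss:def}
A \emph{parabolic bundle} is a rank two bundle $E$ with Iwahori structure at $\Sigma_1$. It has twists $E(D)$ for $D\in\ha\mathbb Z[\Sigma_1(\kbar)]$. A Shtuka with twist $D$ over a $\kbar$-scheme is a chain
\[E_0\dashrightarrow E_1\dashrightarrow\cdots\dashrightarrow E_r=(\tau E_0)(D),\]
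whose $i$-th step is an elementary modification at the leg $x_i$. The step is upper or lower according to a sign $\pm1$.

Let $\Sigma_\infty$ be the set of places $v$ for which $2\sum_{x|v}D_x$ is odd. The associated stack $\Pi:\Sht^r\to X^r$ of $\mathrm{PGL}_2$-Shtukas depends only on $r$, $\Sigma_1$ and $\Sigma_\infty$. It is smooth, and $\Pi$ is separated and is smooth over $U_1^r$ \cite[\S3.2]{YZ}.

A \emph{pivot} at $x\in\Sigma_1(\kbar)$ of type $a\in\{0,\ha\}$ is an identification of parabolic bundles $E,E'$ away from $x$ under which the bundles underlying $E(ax)$ and $E'(ax)$ agree. Let $E\subset E'$ be an upper modification at $x$. As lattices at $x$, either $E=E'(-\ha x)$, or else
\[E(-\tfrac12x)=E\cap E'(-\tfrac12x)=E'(-x).\]
So the modifications at $x$ form two projective lines, namely the pivots of either type between $E$ and $E'(-\ha x)$. The lines meet where these two parabolic bundles are equal.

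\subsection{Operators on cohomology}\label{ss:op}
Over $U_1^r$ we have the following standard operators \cite[\S\S3--5]{VL}. Their construction is local at the legs, so the twist plays no role. All of them commute with $\sH$.

\subsubsection{Permutations} Forgetting $E_i$ is a small map. Its exceptional locus $\mathbf E_i$ lies over $x_i=x_{i+1}$ and is a $\PP^1$-bundle over $\Sht^{r-2}\times U_1$. Exchanging the two modifications is the flop of $\mathbf E_i$. This gives an operator $s_i$ on $R\Pi_!\Lambda$.

\subsubsection{Creation and annihilation} The correspondence $\mathbf E_i$ gives mutually adjoint maps $\cre_i,\an_i$ between the cohomology sheaves for $r-2$ legs and those for $r$ legs restricted to $x_i=x_{i+1}$. On the relevant diagonals,
\begin{equation}\label{TL}
\an_i\cre_i=-2,\qquad \an_i\cre_{i+1}=1,\qquad s_i=1+\cre_i\an_i .
\end{equation}

\subsubsection{Partial Frobenii} Starting the chain at $E_1$ defines a universal homeomorphism of $\Sht^r$ over $(x_1,\dots,x_r)\mapsto(x_2,\dots,x_r,\Fr\,x_1)$. With the $s_i$, it gives commuting partial Frobenius structures $\Fr_i$ on the cohomology sheaves. They are permuted by the $s_i$ and are compatible with creation.

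\subsubsection{The congruence relation} Suppose that $x_1$ lies over a place $v\notin\Sigma_1$ and no other leg does. On the cohomology of this fiber, $\phi=\Fr_1^{\deg v}$ satisfies
\begin{equation}\label{ES}
\phi^2-h_v\phi+q_v=0 .
\end{equation}
Indeed, the correspondence $h_v$ is the stack with an extra Iwahori structure at $v$. It is finite flat of degree $q_v+1$ over both factors near our fiber. Its fiber is reduced, by the local equations in \cite[\S3.1]{YZ}, and is the union of two pivot loci. These are the graph of $\phi$ and its transpose. So $h_v=\phi^*+\phi_*$ and $\phi_*\phi^*=q_v$.

\subsection{Good fibers}
By \cite[\S3.5]{YZ}, $\sH$ acts on $R\Pi_!\Lambda$ over $X^r$, and every element of the Eisenstein ideal has constructible image on each perverse cohomology sheaf. This ideal is not contained in $\fm$. Hence some element of $\sH-\fm$ has constructible image on each $R^j\Pi_!\Lambda$. It follows that
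\[\cF^j_r=(R^j\Pi_!\Lambda)_\fm\]
is a constructible direct summand, cut out by an element of $\sH$. Let $H^j_r$ be its geometric generic stalk. For $\Sigma_\infty=\varnothing$, results like the following are in \cite{LZ,Xu}. The proof of (1) is Xue's argument.

\begin{prop}\label{p:good}
\begin{enumerate}
\item Every stalk of $\cF^j_r$ over $U_1^r$ injects into $H^j_r$.
\item $H_r^j=0$ unless $\Sigma_1=\Sigma$ and $j=r$. In that case $\fm H^r_r=0$, and there is an isomorphism $H_r^r\cong\rho^{\boxtimes r}$ compatible with partial Frobenii. Under it the $s_i$ permute the factors without signs, and $\cre_i$ inserts a generator of $\wedge^2\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
A constructible sheaf with partial Frobenii on a power of a curve is lisse on a power of a dense open subset \cite[\S8]{VL}.

(1) We generize one leg at a time, keeping the others at fixed geometric points. It suffices to show that a section $u$ supported at $x_1=a$ is zero. Consider the germ $\cre_2u$ at $(a,a,a)$ of $\cF^{j+2}_{r+2}$ restricted to the surface $\{(z_1,z_2,a)\}$. It vanishes generically on $z_2=a$, hence at the generic point of the surface. So it vanishes on the lisse locus, and thus generically on $z_1=z_2$. Therefore $u=\an_1\cre_2u$ is a germ of a constant sheaf on $z_1=z_2$ that vanishes generically. Hence $u=0$.

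(2) Suppose first that $r\le1$. Then $H^j_r$ is killed by $\fm$. It has dimension $2^r$ if $\Sigma_1=\Sigma$ and $j=r$, and is zero otherwise. For $r=0$ this is the Jacquet--Langlands correspondence with multiplicity one. For $r=1$ the stack is a Drinfeld or Drinfeld--Stuhler modular curve (see \cite[\S3.2.3]{YZ} and the Morita equivalence in \cite{Sp}), and the assertion is in \cite{Dr1} and \cite[\S14]{LRS}.

For $r\geq1$, Drinfeld's lemma \cite{HRS} makes $H=H^j_r$ a representation of a product of $r$ Weil groups. By \eqref{ES} and Chebotarev's theorem, each element of each factor satisfies on $H/\fm H$ its characteristic polynomial in $\rho$. As $\rho$ is irreducible of rank two, the theorem of Boston--Lenstra--Ribet \cite{BLR} says that such a representation is a sum of copies of $\rho$. So $H/\fm H$ is a sum of copies of $\rho^{\boxtimes r}$.

Let $r\ge2$, and identify $H$ with the stalk at the generic point of $x_{r-1}=x_r$. Let $Q$ be its quotient by the subrepresentation generated by the image of $\cre_{r-1}$. By \eqref{TL}, $s_{r-1}=1$ on $Q$. So the last two Weil groups act on $Q$ in the same way. They commute with each other, so this action is abelian. Hence $Q/\fm Q=0$, and $Q=0$.

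By induction, $\fm H=0$ and $H$ vanishes in the stated cases. In the remaining case $\cre_{r-1}$ is injective, and the diagonal of the last two groups acts on its image by $\det\rho$. So this image generates exactly one copy of $\rho^{\boxtimes r}$. Finally $s_i$ is a scalar times the flip, and both act by $-1$ on the image of $\cre_i$.
\end{proof}

Let $\delta\in\wedge^2\rho$ be the class of $\pp_F$, so that $(\delta,\delta)=-2$. We normalize $\varphi_r:H^r_r\to\rho^{\boxtimes r}$ by
\begin{equation}\label{norm}
\varphi_r(\cre_{r-1}a)=\varphi_{r-2}(a)\otimes\delta .
\end{equation}
Invariant pairings on $\rho^{\boxtimes r}$ are proportional, and $(\cre\,a,\cre\,b)=-2(a,b)$. Hence for all $r$,
\begin{equation}\label{deg}
(\varphi_ra,\varphi_rb)=\deg\varphi\cdot(a,b).
\end{equation}

\subsection{Bad fibers}
\begin{prop}\label{p:bad}
Let $\Sigma_1=\Sigma$. For $j>r$, the sheaf $\cF^j_r$ vanishes on all of $X^r$.
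\end{prop}
\begin{proof}
Fix a $\kbar$-point with $s$ legs in $\Sigma$. Shrink $\sH$ so that it avoids all the legs. By \S\ref{ss:def}, the fiber is a union of closed substacks in which each bad leg is replaced by a pivot. In their intersections some pivots are omitted. The deepest intersection has no pivot and is a good fiber with $r-s$ legs. In the Mayer--Vietoris spectral sequence it contributes only in degree $(r-s)+s=r$, by Proposition \ref{p:good}.

It remains to show that a stack $B$ of chains of modifications and pivots, with a pivot at some place $v$, has no cohomology at $\fm$. We claim that after perfection $B$ is an iterated $\PP^1$-bundle over a similar stack with no level at $v$, compatibly with $\sH$. Repeating this leads to a good fiber of level smaller than $\Sigma$, where Proposition \ref{p:good} applies.

Over a perfect base, extend the chain periodically in both directions using $E\mapsto(\tau E)(D)$. Each geometric point $x|v$ then carries infinitely many pivots. For each $E_i$ and each $x|v$, keep only the lattice class at $x$ that is preserved by the next pivot at $x$. This gives a periodic chain without level at $v$. A pivot becomes an elementary modification if the next pivot at $x$ has the other type, and an isomorphism otherwise.

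What has been forgotten is one line between any two consecutive pivots at $x$. It is determined by the new chain if their types differ, and is arbitrary if their types agree. There are finitely many such intervals modulo periodicity. This proves the claim.
\end{proof}

\section{Theta cycles}\label{s:theta}

From now on the level is $\Sigma$. In this section we construct cycles on products of three moduli spaces of Shtukas.

\subsection{Chains of Lagrangians}
Let $V$ be a symplectic space over $k$. Let $\bH=V\times\mathbb A^1$ be the Heisenberg group, with
\[(v,z)(v',z')=(v+v',z+z'+\tfrac12\langle v,v'\rangle).\]
Isotropic subspaces are subgroups through $v\mapsto(v,0)$. Fix a nontrivial character $\psi$ of the center $k$ of $\bH(k)$.

A \emph{chain} over a $\kbar$-stack $S$ is a sequence of Lagrangian subbundles $L_0,\dots,L_r=\tau L_0$ of $V\otimes\cO_S$, such that the $L_{i-1}+L_i$ are subbundles. Put $K_i=L_{i-1}\cap L_i$. We assume that the ranks of the $L_i/K_i$ add up to an even number $2m$. Let $f:Y\to S$ classify the points of
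\[\bH/K_1\times_{\bH/L_1}\bH/K_2\times\cdots\times_{\bH/L_{r-1}}\bH/K_r\]
whose image in $\bH/L_r$ is the Frobenius of their image in $\bH/L_0$. The group $\bH(k)$ acts on $Y$, and the unit gives a section $s:S\to Y$.

For a Lagrangian $J\subset V$ defined over $k$, let $S_J$ be the open set where $L_0$, and hence $L_r$, is transversal to $J$. These sets cover $S$. On $S_J$ consider the bundle of rank $2m$
\[B=\Big\{(l_i)\in\bigoplus_{i=0}^rL_i\ \Big|\ \sum l_i\in J\Big\}\Big/\bigoplus_{i=1}^r K_i,\]
where $K_i$ is embedded antidiagonally in $L_{i-1}\oplus L_i$. Put $\lambda(l)=\sum l_i$ and $Q(l)=\ha\sum_{i<j}\langle l_i,l_j\rangle$, so that $l_0l_1\cdots l_r=(\lambda(l),Q(l))$ in $\bH$. Identifying $\bH/L_0$ and $\bH/L_r$ with $J\times\mathbb A^1$ gives
\begin{equation}\label{chart}
Y|_{S_J}=\{(x,z,l)\in J\times\mathbb A^1\times B\mid \Fr(x)-x=\lambda(l),\ z^q-z=Q(l)\}.
\end{equation}

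\begin{lem}\label{l:W}
\begin{enumerate}
\item The form $Q$ is nondegenerate (compare \cite{Th}).
\item The $\psi$-part of $Rf_*\Lambda$ is $\cW[-2m]$ for a local system $\cW$ compatible with base change. Its stalks are irreducible under $\bH(k)$.
\item On $S_J$, the line $\cW^J$ of $J$-invariants is the quadratic character given by the discriminant of $Q$. For a maximal isotropic $I\subset B$, it is spanned by the $\psi$-component of the class of $\Gamma_I=\{z=0,\ l\in I\}$.
\item On all of $S$, $(\cW^J)^{\otimes4}$ has a trivialization compatible with isomorphisms of $(S,V,J,L_\bullet)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Since $J$ is isotropic, the polar form of $Q$ is $\sum_j\langle p_j,l'_j\rangle$, where $p_j=l_0+\dots+l_{j-1}$. Suppose $l$ is in the radical. Then there is $y\in J$ with $p_j-y\in L_j$ for all $j$. Taking $j=0$ gives $y=0$. So $p_j\in K_j$ for $1\le j\le r$, and $p_{r+1}\in L_r\cap J=0$. Thus $l=0$ in $B$.

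(2) By \eqref{chart}, the $\psi$-part is the sum over $\xi\in J^\vee$ of the direct images from $B$ of the Artin--Schreier sheaves $\mathcal L_\psi(Q+\xi\lambda)$. Complete the square and trivialize $Q$ \'etale locally. Each summand is then a rank one local system in degree $2m$, equal to the direct image with compact support. The total rank is $\#J$, which is the dimension of the irreducible representation with central character $\psi$.

(3) The line $\cW^J$ is the summand $\xi=0$. By the K\"unneth formula we may take $Q=uv$. Integration over $v$ shows that $\{z=u=0\}$ has nonzero $\psi$-component. The other isotropic line gives the opposite class, because the sum is the divisor of $z$.

(4) By Poincar\'e duality, the lines $\cW^J$ for $\psi$ and $\psi^{-1}$ are dual. Their squares are the lines attached to $(V^2,J^2,L_\bullet^2)$. Choose $a,b\in k$ with $a^2+b^2=-1$. The matrix $\left(\begin{smallmatrix}a&b\\-b&a\end{smallmatrix}\right)$ preserves these Lagrangians and negates the symplectic form. So it identifies the two squares.
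\end{proof}

For $\gamma\in H^0(S,\cW)=H^{2m}(Y)^\psi$, put $\theta(\gamma)=s^*\gamma\in H^{2m}(S)$.

\begin{cor}[of Lemma \ref{l:W}]\label{c:alg}
Let $S$ be a smooth Deligne--Mumford stack of finite type over an algebraically closed field. If $\cW$ is constant, every $\theta(\gamma)$ is algebraic.
\end{cor}
\begin{proof}
Assume $S$ connected. Choose $I$ over a finite \'etale cover of a dense open subset. Push $\Gamma_I$ forward to $Y$ and take the closure. The conjugates of $\Gamma_I$ have the same $\psi$-component because $\cW$ is constant. So we get a nonzero algebraic class in $H^{2m}(Y)^\psi$. Its $\bH(k)$-translates span that space, and $Y$ is smooth.
\end{proof}

We will need a formula for the discriminant. The bundles $L_{i-1}/K_i$ and $L_i/K_i$ are dual. This gives isomorphisms
\[\kappa_i:\det L_{i-1}\cong\det L_i\otimes\det(L_{i-1}/K_i)^{2}.\]
Let $e_0\in\det L_0$ and $e_r=\tau e_0\in\det L_r$ map to a fixed $k$-rational generator of $\det(V/J)$. Then, in $(\det B)^2$,
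\begin{equation}\label{disc}
(\mathrm{disc}\,Q)^{-1}=\pm\,\kappa_r\cdots\kappa_1(e_0)/e_r .
\end{equation}
Both sides make sense on the irreducible variety of sequences with no Frobenius condition. So we may assume that all $L_i$ are transversal to $J$. Then $B$ is the orthogonal sum of the spaces for the single steps. For one step the polar form is the pairing of $L_0/K_1$ with $L_1/K_1$, which gives \eqref{disc}.

\subsection{Two calculations}
\begin{lem}\label{l:del}
Let $0<i<r$. Suppose that deleting $L_i$ leaves a chain with invariant $m'=m-b$. Suppose also that $K''=L_{i-1}\cap L_i\cap L_{i+1}$ has constant corank $b$ in $L_{i-1}\cap L_{i+1}$. Then there is a canonical $\bH(k)$-isomorphism $\cW'\cong\cW$ under which
\[\theta(\gamma)=c_b\big(L_i/(K_i+K_{i+1})\big)\cdot\theta'(\gamma).\]
\end{lem}
\begin{proof}
Define $Y''\subset Y$ by replacing $\bH/K_i\times_{\bH/L_i}\bH/K_{i+1}$ with $\bH/K''$. In \eqref{chart} it is given by the subbundle $l_i=0$ of $B$, of corank $b$. The map $Y''\to Y'$ is an affine bundle of rank $b$. Pullback followed by the Gysin map carries a class $[\Gamma_{I'}]$ to a class $[\Gamma_I]$, so it gives $\cW'\cong\cW$. The section $s$ lies in $Y''$, whose normal bundle along $s$ is $L_i/(K_i+K_{i+1})$. Now apply the self-intersection formula.
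\end{proof}

\begin{lem}\label{l:pol}
Let $V=V^+\oplus V^-$ be a Lagrangian splitting with $L_i=L_i^+\oplus L_i^-$, where all $L_i^+$ have the same rank. Let $w\in V^+$. Suppose that $S$ is smooth and that $Z_w=\{w\in L_i\text{ for all }i\}$ is smooth of codimension $m$. Then the line $w\cW^{V^-}$ has a canonical nowhere vanishing section $\gamma_w$, and $\theta(\gamma_w)=[Z_w]$.
\end{lem}
\begin{proof}
Let $\Gamma\subset Y$ be the locus of points that lie in $V^-/K_i^-\subset\bH/K_i$ for all $i$. It is stable under $V^-$. The charts with $J=J^+\oplus J^-$ cover $S$. In such a chart $\Gamma$ is smooth of codimension $m$, and its $J^+$-translates form $\Gamma_{B^-}$. So the $\psi$-component of $[\Gamma]$ vanishes nowhere. Let $\gamma_w$ be $q$ times the $\psi$-component of $[w\Gamma]$. We have $s^{-1}(w\Gamma)=Z_w$, and $s$ misses the other central translates of $w\Gamma$.
\end{proof}

\subsection{Triples of Shtukas}\label{ss:triple}
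Let $\mathcal X$ be the square root stack of $X$ along $\Sigma$, and let $\omega=\omega_X(\ha\Sigma)$ be its dualizing sheaf. Parabolic bundles are the rank two bundles on $\mathcal X$ on which each stabilizer $\mu_2$ has both eigenvalues. An example is $\cO\oplus\omega$.

Let $r\geq2$, and let $\Omega$ be an algebraic closure of $\kbar(X^r)$. Let $T$ be the spectrum of a valuation ring of $\Omega$ lying over the generic point of $x_{r-1}=x_r$. Denote its closed point by $t$. We consider triples $(E^1,E^2,E^3)$ of Shtukas over $T$. The third has legs $x_{r-1},x_r$ with signs $(+,-)$ and no twist. For the other two there are two cases.
\begin{enumerate}
\item[(A)] $E^2$ has legs $x_1,\dots,x_{r-2}$ with signs $+$ and twist $D$. The Shtuka $E^1$ has all $r$ legs, with signs $(-,\dots,-,+)$ and twist $-D$.
\item[(B)] $r=2$ and $\infty\in\Sigma(\kbar)$. The Shtuka $E^2$ has the leg $x_2$ with sign $+$ and twist $\ha\infty$, while $E^1$ has the leg $x_1$ with sign $-$ and twist $-\ha\infty$.
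\end{enumerate}

Let $N\subset U$ be a nonzero effective divisor. We add level structures identifying $E^1,E^2,E^3$ on $2N$ with $\cO^2,\cO^2,\cO\oplus\omega$. We also fix the determinants $\delta^j$, as rank one Shtukas with level structure over $T$. The choice of $\delta^2$ is arbitrary, $\delta^3$ is the one with special fiber $\omega\subset\omega(x_r)\supset\omega$, and $\delta^1\delta^2\delta^3=\omega$. The resulting moduli stacks $S_j$ are finite \'etale over the stacks of $\mathrm{PGL}_2$-Shtukas.

Fix arbitrarily large quasi-compact open substacks of the latter, before choosing $N$. Replace each $S_j$ by the preimage, and put $\bS=S_1\times_TS_2\times_TS_3$.

The bundles $\cM_i=E_i^1\otimes E_i^2\otimes E_i^3$ carry $\omega$-valued symplectic forms, and $\cM_r=\tau\cM_0$. Each $\cM_i/(\cM_{i-1}\cap\cM_i)$ has length two. Take $N$ so large that $H^0(\cM_i(x_1+\dots+x_r-N))=0$ at all points of $\bS$. The level structures identify $\cM_i(N)/\cM_i(-N)$ with a constant space $V$, which is symplectic for the residue pairing. By Serre duality, the
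\[L_i=H^0(\mathcal X,\cM_i(N))\subset V\otimes\cO_{\bS}\]
form a chain with $m=r$. Moreover, sums and intersections of the $L_i$ correspond to those of the $\cM_i$.

\begin{lem}\label{l:const}
The local system $\cW$ is constant on each connected component of $\bS$.
\end{lem}
\begin{proof}
As $\bS$ is normal, it suffices to show that $\mathrm{disc}\,Q$ is a square at each generic point of $\bS_\Omega$. Let $\mathfrak B_i$ be the $\Omega$-stack of triples of parabolic bundles with determinants $\delta^j_i$.

First, every $\mu_2$-torsor on $\mathfrak B_i$ is trivial. Forgetting the flags is an iterated $\PP^1$-bundle, so we may consider ordinary bundles with fixed determinant. The extensions with a fixed very negative line subbundle form an affine space. It maps smoothly, with geometrically connected fibers, onto a dense open substack. An affine space has no nontrivial $\mu_2$-torsors.

Second, $\det R\Gamma(\cM_i)$ has a square root $\lambda_i$ on $\mathfrak B_i$. Let $\overline E^j$ be the underlying bundles on $X$. Deligne's formula \cite[\S7.3]{De} says that, for bundles with fixed determinants,
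\[\det R\Gamma(G\otimes G')\cong\det R\Gamma(G)^{\mathrm{rk}\,G'}\otimes\det R\Gamma(G')^{\mathrm{rk}\,G}.\]
So $\det R\Gamma(\bigotimes\overline E^j)$ is a square. The direct image of $\cM_i$ on $X$ contains $\bigotimes\overline E^j$. The quotient at $x\in\Sigma(\kbar)$ is the space spanned by tensors with at least two factors in the flag lines $\ell_j$. Its determinant is $\bigotimes_j(\ell_j^2\otimes\det\overline E^j_x)$, which is again a square.

We take for $\lambda_r$ the Frobenius twist of $\lambda_0$. The Hecke stack of the $i$-th step is a $\PP^1\times\PP^1$-bundle over $\mathfrak B_{i-1}$. By the residue theorem, $\kappa_i$ comes from an isomorphism on this stack, defined by the residue pairing at $x_i$. Its square roots $\lambda_{i-1}\cong\lambda_i\otimes\det(L_{i-1}/K_i)$ form a $\mu_2$-torsor, so one exists. At the generic point write $e_0=u\beta^2$, with $\beta$ a generator of $\lambda_0$ and $u$ a scalar. Then $e_r=u^q(\tau\beta)^2$. By \eqref{disc}, the discriminant is $\pm u^{q-1}$ times a square, hence a square.
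\end{proof}

Put $S=S_{2,t}$. The fiber $S_{3,t}$ contains the projective line of chains $\cO\oplus\omega\subset E\supset\cO\oplus\omega$. In case (B), duality identifies $S_{1,t}$ with $S$. In case (A), it identifies the exceptional locus $E^1_{r-2}=E^1_r$ with a $\PP^1$-bundle over $S$. In both cases we obtain a substack $\mathbf B\subset\bS_t$ with a projection $b:\mathbf B\to S\times S$. The fibers of $b$ are $(\PP^1)^2$ in case (A) and $\PP^1$ in case (B). We choose the open substacks so that they contain these fibers.

Let $G_N=\ker(\mathrm{SL}_2(\cO_{2N})\to\mathrm{SL}_2(\cO_N))$. Let $Z\subset S\times S$ be the union of the graphs of its elements.

\begin{prop}\label{p:theta}
There is a class $\theta\in H^{2r}(\bS)$, algebraic on $\bS_\Omega$, such that $b_*(\theta|_{\mathbf B})=\epsilon\cdot[Z]$. Here $\epsilon$ is locally constant, nowhere zero, and invariant under $G_N$ acting on the first factor.
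\end{prop}
\begin{proof}
The splitting $\cO\oplus\omega$ gives $V=V^+\oplus V^-$ with $V^+=\mathrm{Mat}_2(\cO(N)/\cO(-N))$. Let $w\in V^+$ be the identity matrix. The group $G_N$ acts on $\bS$ and $V$ through $E^1$, preserving $V^\pm$ and $w$. By Lemmas \ref{l:const} and \ref{l:W}(4), the stabilizer of a component of $\bS$ acts on the sections of $w\cW^{V^-}$ by a character of order dividing $4$. This character is trivial because $\#G_N$ is odd. So $w\cW^{V^-}$ has a $G_N$-invariant nowhere vanishing section $\gamma$. Put $\theta=\theta(\gamma)$. It is algebraic by Corollary \ref{c:alg}.

On $\mathbf B$ we delete $L_{r-1}$, using Lemma \ref{l:del}. In case (A), $L_{r-2}=L_r$ and the triple intersection has corank two. On each fiber of $b$ the bundle of that lemma is $\cO(-1,-1)^{2}$, whose Euler number is $2$. In case (B), $L_0\cap L_2$ has corank two and the triple intersection has corank three. On each fiber the bundle is $E^3_1/E^3_0=\cO(-1)$. In both cases the Euler number is nonzero.

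The remaining chain comes from $S\times S$. It is attached to $\mathcal Hom(E_i,E_i')\otimes(\cO\oplus\omega)$, for two Shtukas $E,E'$ with the same determinant. The locus $Z_w$ classifies homomorphisms of Shtukas $E\to E'$ congruent to $1$ modulo $N$. The determinant of such a map is a constant congruent to $1$, so the map is an isomorphism of determinant $1$. Thus $Z_w=Z$, and Lemma \ref{l:pol} applies. Finally, $\gamma/\gamma_w$ is locally constant, nowhere zero and $G_N$-invariant.
\end{proof}

\section{The modular parametrization}\label{s:mod}

\subsection{A birational invariant}
Keep $\Omega$ as above, for any $r$. We consider representations of open subgroups of $\mathrm{Aut}(\Omega/\kbar(X^r))$. On each of these subgroups $\rho^{\boxtimes r}$ is irreducible. Call a representation \emph{negligible} if $\rho^{\boxtimes r}$ is not a constituent of its restriction to any open subgroup.

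The cohomology of a Deligne--Mumford stack of finite type and dimension $<r$ over $\Omega$ is negligible. Indeed, blow up $X^r$ at $(\infty,\dots,\infty)$, with $\infty\in\Sigma(\kbar)$. The logarithm $\mathcal N$ of the monodromy of $\rho^{\boxtimes r}$ around the exceptional divisor has $\mathcal N^r\ne0$. By the monodromy theorem, $\mathcal N^r=0$ on the cohomology of a smooth projective variety of dimension $<r$. Stratification and de Jong's alterations reduce the claim to that case.

Let $S/\Omega$ be smooth, separated and of finite type, of dimension $r$. A dense open substack has a finite \'etale cover that is open in a smooth projective variety. The cohomology of that variety is semisimple by Deligne's theorem. Hence, modulo negligible representations,
\[H^r_c(S)\cong H^r(S)\cong m(S)\otimes\rho^{\boxtimes r}\]
for a vector space $m(S)$ with a perfect pairing. It does not change when $S$ is replaced by a dense open substack. So we may define it for $S$ locally of finite type, as a direct sum over components.

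A cycle of codimension $r$ on $S\times S'$ induces a map $m(S)\to m(S')$. A composite of two such maps is again induced by a cycle, as one sees by taking closures in the projective models. Call $u\in m(S)$ \emph{algebraic} if it is the image under a cycle of the inclusion $\rho^{\boxtimes r}\subset H^r(C^r)$.

\subsection{Algebraicity}
Let $u_r=\varphi_r^{-1}$, viewed in $m(\Sht^r_\Omega)$. Then $u_0$ is algebraic, and so is $u_1$ by Zarhin's theorem.

In case (A) of \S\ref{ss:triple}, let $u,u'$ be the pullbacks of $u_r,u_{r-2}$ to $S_1,S_2$. In case (B), let them be the pullbacks of $u_1$. The identifications of different signs, twists and duals commute with $\sH$, so they change these maps only by scalars. Choose the open substacks large enough to support these classes on both fibers.

The cup product on the image of $u_{r-2}$, or of $u_1$, is nonzero. So we can choose $\delta^2$ and a component $S^0$ of $S_2$ on which it is nonzero. Replace $u'$ by its restriction to $S^0$.

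Pairing $\theta$ with $u\otimes u'$ gives an equivariant map into $H^2(S_{3,\Omega})$. \emph{This map is nonzero.} To see this, evaluate it on the class coming from the line in $S_{3,t}$. In case (A), also take the argument of $u$ of the form $v\otimes\delta$. By \eqref{norm}, the value can be computed on $\mathbf B$. By Proposition \ref{p:theta}, it is the cup product on $S^0$ times a nonzero constant times $\#G_N$.

The stack $S_3$ involves only the last two legs. So in case (A) the map factors through the coinvariants of $\mathrm{SL}_2^{r-2}$, which are $\rho^{\boxtimes2}$. In both cases we obtain an element
\begin{equation}\label{nonzero}
0\neq\theta(u,u')\in m(S_3).
\end{equation}

\begin{lem}\label{l:two}
Every element of $m(S_3)$ is algebraic.
\end{lem}
\begin{proof}
The stack $S_3$ is open in a geometric generic fiber of Drinfeld's moduli of rank two Shtukas, taken modulo an id\`ele $a$ of nonzero degree. Up to semisimplification and sums of characters, the cohomology of this tower is $\bigoplus\pi'\otimes(\rho_{\pi'}\boxtimes\rho_{\pi'}^\vee)$. The sum is over the cuspidal representations of $\mathrm{GL}_2(\mathbb A_F)/a^{\mathbb Z}$, each occurring once; see \cite{Dr2} and \cite[Chapter VI]{LL}.

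Since $\rho$ has monodromy $\mathrm{SL}_2$, a local system $\rho_{\pi'}$ agrees with $\rho$ on a geometric open subgroup only if it is a twist of $\rho$. So the space $m$ of the tower is $\bigoplus_\chi\pi\otimes\chi$, without multiplicities.

The algebraic elements are stable under Hecke correspondences. They are also stable under multiplication by the locally constant functions $\chi\circ\det$, which permute the summands transitively. Finally, \eqref{nonzero} in case (B) is a nonzero algebraic element. Hence all elements are algebraic.
\end{proof}

\begin{prop}\label{p:Phi}
For any $\Sigma_\infty\subset\Sigma$ and $r\equiv\#\Sigma_\infty\bmod2$, there is a class
\[\Phi_r=\pp^{\otimes r}\Phi_r\in\Ch_{2r}(\Sht^r\times_{X^r}\cC^r)\]
which acts on the generic stalk of $R^r\Pi_!\Lambda$ as the projection to $H^r_r$ followed by $\varphi_r$.
\end{prop}
\begin{proof}
We show by induction that $u_r$ is algebraic. In case (A), choose $u''\in m(S_3)$ pairing nontrivially with \eqref{nonzero}. Then $u'$ is algebraic by induction, and $u''$ by Lemma \ref{l:two}. Apply $\theta$ to $u'\otimes u''$ and push forward to $\Sht^r_\Omega$. We get an algebraic element that pairs nontrivially with $u_r$. The Hecke operator projecting onto $H^r_r$ is self-adjoint, so it carries this element to a nonzero multiple of $u_r$.

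Take a cycle inducing $u_r$, transpose it, and compose with that Hecke operator and with $\pp_F^{\otimes r}$. After scaling, it induces the required map. This map is Galois equivariant, so we may average the cycle over its conjugates over $\kbar(X^r)$. Now take the closure and apply $\pp^{\otimes r}$.
\end{proof}

\section{A relation in the Chow ring}\label{s:chow}

In this section we prove Theorem \ref{th:fin}. The pullback of $\rho$ to a finite separable cover of $X$ is again attached to a cuspidal representation of nontrivial square-free level \cite{LL}. So it suffices to treat $M(X)$, which we denote by $M$ in this section. Put
\[L(t)=\det\big(1-qt\bF\mid H^1(X_{\kbar},j_*\rho)(1)\big).\]
Let $\fa$ be the ideal of morphisms that factor through a finite-dimensional Chow motive.

\subsection{The Stickelberger relation}
Let $\mathrm{Alt}$ be the antisymmetrizer of $M^{\otimes n}$, and let $\bF_i$ be $\bF$ acting on the $i$-th factor. Define $\vartheta_d\in\End(M^{\otimes n})$ by
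\[\sum_{d\ge0}\vartheta_dt^d=L(t)\cdot\mathrm{Alt}\cdot\prod_{i=1}^n(1-qt\bF_i)^{-1}.\]

\begin{prop}\label{p:stick}
Suppose that $n$ and $\#\Sigma$ are odd and that $n<\#\Sigma-2$. Then $\vartheta_d$ is nilpotent modulo $\fa$ for all large $d$.
\end{prop}
\begin{proof}
Take $\Sigma_\infty=\Sigma$ and all signs $+$. We work over $U^n$.

\emph{Step 1: properness.} By Lau's criterion \cite{La}, Shtukas for a quaternion algebra with $2m$ minuscule legs are proper over the good locus when the algebra ramifies at more than $2m$ places. Choose $\infty\in\Sigma$ and forget the Iwahori structure there. The twist at $\infty$ becomes one more leg. By Morita equivalence we obtain a proper map from $\Sht^n$ to a fiber of the stack with $n+1$ legs for the algebra ramified at $\Sigma-\{\infty\}$. Hence $\Sht^n\to U^n$ is proper.

\emph{Step 2: the cycle.} Let $S^i$ be the stack of rank two Shtukas with $\deg E_0=i$. Then $S^0\sqcup S^1$ is proper and \'etale over $\Sht^n$, of constant degree. Let $(E,E')$ be the universal pair on $S^i\times S^{i+d}$, for $i=0,1$, with legs $(x,y)$. For large $d$, the spaces of parabolic homomorphisms
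\[\mathcal V=\Hom(E_0,E'_0),\qquad\mathcal V'=\Hom(E_0,E'_n)\]
form vector bundles whose ranks differ by $2n$. Both $\mathcal V$ and $\tau\mathcal V=\Hom(E_n,E_n')$ are subbundles of $\mathcal V'$.

Let $\ell$ be the tautological line on $\PP(\mathcal V)$. The zero locus $Z_d$ of $\tau\ell\to\mathcal V'/\ell$ classifies nonzero homomorphisms of Shtukas $\alpha:E\to E'$ modulo $k^\times$. The localized top Chern class is a $2n$-dimensional cycle class on $Z_d$. Let $z_d$ be its image in $\Sht^n\times\Sht^n$.

The direct image of that Chern class on $S^i\times S^{i+d}$ is a polynomial in the Chern classes of $\mathcal V$ and $\mathcal V'$. By Grothendieck--Riemann--Roch, it is a sum of integrals over powers $X^m$ of products $\beta\cdot\beta'$, with $\beta\in\Ch(X^m\times S^i)$ and $\beta'\in\Ch(X^m\times S^{i+d})$. So the correspondence $z_d$ factors through powers of $X$.

By Step 1 we can form $\Phi_n\circ z_d\circ{}^t\Phi_n$ on $\cC_U^n\times\cC_U^n$. By Lemma \ref{l:p}(2), it extends uniquely to some $\zeta_d\in\End(M^{\otimes n})$. Extending each of the factors in the same way shows that
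\[\zeta_d\in\fa .\]

\emph{Step 3: the support.} Every nonzero $\alpha$ is injective. Otherwise its image would give line subbundles $\mathcal L_j\subset E'_j$ on $\mathcal X$ with $\mathcal L_n=(\tau\mathcal L_0)(D)$. For $v\in\Sigma$, count the points over $v$ at which $\mu_2$ acts nontrivially on $\mathcal L_j$. This number is independent of $j$, but twisting by $D$ changes its parity. This is a contradiction.

So $\det\alpha$ has a divisor $\Delta$ of degree $d$, and
\[\tau\Delta+\sum x_i=\Delta+\sum y_i .\]
Each $x_i$ either equals some $y_j$ or lies in $\Delta$. In the first case cancel the pair. In the second, replace $(\Delta,x_i)$ by $(\Delta-x_i,\Fr\,x_i)$. Repeating this, we find $\sigma\in S_n$ and $m_i\ge0$ with
\[y_{\sigma(i)}=\Fr^{m_i}x_i,\qquad\Delta=\Delta_0+\sum_i\sum_{0\le j<m_i}\Fr^jx_i,\]
where $\Delta_0$ is defined over $k$. Thus $z_d$ is a sum of cycles lying over the graphs of finitely many maps $g=(\sigma,m):X^n\to X^n$.

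\emph{Step 4: the generic part.} Let $x$ be generic, and fix $g$ and $\Delta_0$. We describe the possible $E'\supset E$.
\begin{itemize}
\item Along the orbit of $x_i$, $E'$ must be the image of $E$ under $\Fr_i^{m_i}$.
\item At the points of $\Delta_0$ in $U$, it is any Frobenius-stable overlattice of the given colength.
\item At $v\in\Sigma$, the stable overlattices are the $E(jv/2)$, because the local endomorphism algebra is a division algebra.
\end{itemize}
These components of $Z_d$ are reduced. Indeed, $\tau\alpha$ is constant in a first order deformation, and together with $E$ it determines the modifications of $E'$. So $Z_d\to S^i$ is unramified there.

The involution $E\mapsto E(v/2)$ acts on $H^n_n$ by the Frobenius eigenvalue of $(j_*\rho)_v$. For $n=1$ this is the local Jacquet--Langlands correspondence, since $v$ may be regarded as a ramified place of the quaternion algebra. The general case follows by creation. Hence the sum over all $\Delta_0$ of degree $j$ acts on $H^n_n$ by the coefficient $a_j$ of $t^j$ in $L(t)$.

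A permutation of the factors of $C^n$ acts on $\rho^{\boxtimes n}$ with the Koszul sign, whereas the $s_i$ act without it. By Proposition \ref{p:good} and \eqref{deg}, the part of $\zeta_d$ over $g$ therefore has the same generic cohomology class as
\[c\cdot a_{d-\sum m_i}\cdot\mathrm{sgn}(\sigma)\cdot\tilde g^{*}.\]
Here $\tilde g$ is the lift of $g$ to $\cC^n$ by Frobenii and a permutation, and $c\ne0$ does not depend on $g$. The sum of these classes over all $g$ is $c\,n!\,\vartheta_d$.

\emph{Step 5: nilpotence.} Let $\mathcal J\subset\End(M^{\otimes n})$ be spanned by the classes that lie over the graph of some $g$ and are homologically trivial on its generic fiber. We have shown that $\zeta_d-c\,n!\,\vartheta_d\in\mathcal J$.

Over $U^n$, such a class is a morphism $g^*A^{\boxtimes n}\to A^{\boxtimes n}$ of relative Chow motives, and $\tilde g$ identifies the source with the target. So a product of $\nu$ such classes restricts to a composite of $\nu$ generically homologically trivial endomorphisms of $A^{\boxtimes n}$. These are numerically trivial, since traces lie in $\Ch^0(U^n)=\Lambda$. By Lemma \ref{l:p}(3), the composite vanishes once $\nu$ exceeds a fixed bound. By Lemma \ref{l:p}(2), $\mathcal J^\nu=0$. Since $\zeta_d\in\fa$, we get $\vartheta_d^\nu\in\fa$.
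\end{proof}

\subsection{Choice of a cover}
\begin{lem}\label{l:tower}
After enlarging $k$ and replacing $X$ by a finite separable cover, $\#\Sigma$ is odd, $\#\Sigma\geq5$, and every zero of $L(t)$ has multiplicity less than $\#\Sigma-4$.
\end{lem}
\begin{proof}
Enlarge $k$ so that $\Sigma$ has a rational point $\infty$. Take a double cover of $X$ that is split at $\infty$ and ramified at sufficiently many places. By the Golod--Shafarevich argument of Serre \cite{Se}, it has \'etale covers of arbitrarily large degree $d$ in which a point over $\infty$ splits completely. For these covers, $g$ and $\deg\Sigma$ are $O(d)$ and $\#\Sigma\ge d$.

If $\#\Sigma$ is even, take a further double cover that is split at one place of $\Sigma$ and ramified at the others. By Riemann--Roch it can be chosen so that these estimates persist. It now suffices to show that the multiplicities are $o(d)$.

We use the explicit formula method of Drinfeld--Vl\u{a}du\c{t} and Mestre. Fix an integer $B$, and put
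\[\mathcal S=\sum_{0<i<B}(1-i/B)\,q^{-i/2}\,\#X(\mathbb F_{q^i}).\]
The Fej\'er kernel $\sum_{|i|<B}(1-|i|/B)z^i$ is nonnegative on the unit circle and equals $B$ at $z=1$. Summing it over the normalized Frobenius eigenvalues of $X$ gives $\mathcal S\le g+O_B(1)$.

The eigenvalues of $\bF$ have absolute value $1$, and $|\mathrm{Tr}\,\bF^i|\le2q^{-i/2}\#X(\mathbb F_{q^i})$ by the trace formula. Let $\alpha$ be an eigenvalue of multiplicity $m$. Summing the kernel over the eigenvalues of $\alpha^{-1}\bF$ gives
\[Bm\le(4g-4+\deg\Sigma)+4\mathcal S=O(d)+O_B(1).\]
The constant in $O(d)$ does not depend on $B$, and $B$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{th:fin}}
Finite-dimensionality passes to summands, so we may assume the conclusion of Lemma \ref{l:tower}.

Apply Proposition \ref{p:stick} with $n=1$. It shows that some nonzero polynomial in $\bF$ factors through a finite-dimensional motive. The factorization is defined over a finite field, so it commutes with a power of Frobenius. That power satisfies a nonzero polynomial on the finite-dimensional motive. Hence $\bF$ satisfies a nonzero polynomial on $M$. So $M$ is a finite sum of motives $M_\alpha$ on which $\bF-\alpha$ is nilpotent. Each $\alpha$ is nonzero because $\bF$ is invertible.

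Now take $n=\#\Sigma-4$. On $\wedge^nM_\alpha$, the operator $\vartheta_d$ is a nilpotent plus the coefficient of $t^d$ in $L(t)/(1-q\alpha t)^n$. This rational function has a pole. So $\vartheta_d$ is invertible on $\wedge^nM_\alpha$ for some arbitrarily large $d$. By Proposition \ref{p:stick}, the identity of $\wedge^nM_\alpha$ lies in $\fa$. Thus $\wedge^nM_\alpha$ is finite-dimensional. Its cohomology is zero, so it vanishes.

Hence an exterior power of $M$ vanishes, and the same holds for the original $M$. Its exterior powers beyond its rank are finite-dimensional with zero cohomology, so they vanish. Its Frobenius satisfies a polynomial, and the summands $M_\alpha$ with zero cohomology vanish too.\qed

\section{Proof of the main theorem}

We return to $M=M(X')$.

\subsection{Proof of Theorem \ref{th:num}}
We use the base change to $X'^r$ of the class $\Phi_r$ of Proposition \ref{p:Phi}. It acts on proper cycles, so $P^\mu$ is defined. Let $K=R\Pi'_!\Lambda$, viewed as the inductive system over quasi-compact open substacks of $\Sht'^r$. Choose $h_0\in\sH$ that acts on the generic stalk as the projector onto $H^r_r$, and as the identity on the $\pi$-part of $H_c^{2r}(\Sht'^r)$. The second condition is achieved by passing to $1-(1-h_0)^n$ for large $n$.

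By Proposition \ref{p:bad}, $H^*(X'^r,\tau_{>r}K)_\fm=0$. So $Z^\mu_\pi$ and $Z^{\mu'}_\pi$ lift to $H^{2r}(X'^r,\tau_{\le r}K)$. Consider the two pairings $K\otimes K\to\Lambda[-2r]$ given by
\[(\Phi_r\,\cdot\,,\Phi_r\,\cdot\,)\qquad\text{and}\qquad\deg\varphi\cdot(h_0\,\cdot\,,h_0\,\cdot\,).\]
On $\tau_{\le r}K\otimes\tau_{\le r}K$, each is determined by a map of sheaves $(R^r\Pi'_!\Lambda)^{\otimes2}\to\Lambda$. A map to the constant sheaf is determined by its generic stalk. There the two maps agree, by \eqref{deg}. Therefore
\[(P^\mu,P^{\mu'})=\deg\varphi\cdot(Z^\mu_\pi,Z^{\mu'}_\pi),\]
and \eqref{YZ} finishes the proof.\qed

\subsection{Relations among Heegner--Drinfeld cycles}\label{ss:cliff}
Fix the choices at $\Sigma$, and take all signs to be $+1$. Let $z_r\in W^{\otimes r}$ be the class of $P^\mu$, viewed as a multilinear form on $W^\vee$. Let $\beta\in W^{\otimes2}$ be the class of the involution $\sigma$ of $X'/X$ acting on $M$. It is symmetric, nondegenerate and $\bF$-invariant.

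\begin{lem}\label{l:cliff}
We have
\begin{align*}
z_r(\dots,w,w',\dots)+z_r(\dots,w',w,\dots)&=-\beta(w,w')\,z_{r-2}(\dots),\\
z_r(w_2,\dots,w_r,w_1\circ\bF)&=(-1)^{r-1}z_r(w_1,\dots,w_r).
\end{align*}
\end{lem}
\begin{proof}
Let $U'\subset X'$ be the preimage of $U-R$. Since $W^{\otimes r}$ injects into $H^r(U'^r,\rho^{\boxtimes r})$, we may work over $U'^r$. There $z_r$ is the image of $[\cZ^\mu]\in H^{2r}(U'^r,K)$ under localization at $\fm$ followed by $\varphi_r$. This map is compatible with the operators of \S\ref{ss:op}. By Proposition \ref{p:good} and the Koszul rule, $s_i$ acts on $W^{\otimes r}$ as minus the flip.

Recall from \cite[\S4]{YZ} that $\cZ^\mu$ is the image of a stack of rank one Shtukas $\mathcal L_i=\mathcal L_{i-1}(x_i')$ on $X'$. This stack is proper and \'etale over $X'^r$, and $E_i$ is the direct image of $\mathcal L_i$. The construction commutes with the exchange of two legs away from $x_i=x_{i+1}$. The preimage of $\mathbf E_i$ is the divisor $x'_{i+1}=\sigma x'_i$. It is reduced, because $x_i=x_{i+1}$ cuts it out locally. This divisor is the product of $U'$ with the stack for $r-2$ legs.

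By the blow-up formula, the flop sends $\cZ^\mu$ to $\cZ^\mu$ plus the $\PP^1$-bundle over this divisor. By \eqref{norm}, the latter has class $\beta\otimes z_{r-2}$, with $\beta$ in the positions $i,i+1$. This gives the first relation.

Starting the chain at $E_1$ is a universal homeomorphism of degree $q^2$ on $\Sht'^r$. It is compatible with the analogous map of degree $q$ on rank one Shtukas. So it pulls $[\cZ^\mu]$ back to $q[\cZ^\mu]$. On $W^{\otimes r}$ it acts by $q\bF$ in one factor, composed with $r-1$ of the $s_i$. This gives the second relation.
\end{proof}

\begin{lem}\label{l:lin}
Let $W$ be any finite-dimensional space with an automorphism $\bF$ and a nondegenerate invariant symmetric tensor $\beta$. Let $(z_r)$ be a nonzero system, indexed by the integers $r\geq0$ of one parity, that satisfies these relations. Then its first nonzero term $z_s$ has $s=\dim W^{\bF=1}$ and spans $\wedge^s(W^{\bF=1})$.
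\end{lem}
\begin{proof}
By the first relation, $z_s$ is alternating. By the second, it lies in $\wedge^s(W^{\bF=1})$. Let $w\in W^\vee$ be $\bF$-invariant. In $z_{s+2}(w,w_0,\dots,w_s)$, move $w$ to the end using the first relation, and compare with the second. We get $\beta(w,\cdot)\wedge z_s=0$. The vectors $\beta(w,\cdot)$ fill $W^{\bF=1}$, so $s=\dim W^{\bF=1}$.
\end{proof}

\subsection{Conclusion of the proofs}
\subsubsection{Proof of Theorem \ref{th:chow}}
The numerical motives generated by $M$ form a semisimple Tannakian category \cite{Ja}. Let $\overline W$ be the image of $M$ under a fiber functor. The operator $\bF$ has the same characteristic polynomial on $\overline W$ as on $W$, since traces are intersection numbers. A power of $\bF$ is central in the semisimple algebra of numerical endomorphisms of $M$. So $\bF$ is semisimple on $\overline W$, and $\dim\overline W{}^{\bF=1}=r$.

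The relations of Lemma \ref{l:cliff} are identities between algebraic classes, so they hold in $\overline W$. By Theorem \ref{th:num}, $(P,P)\ne0$. So the system is nonzero in $\overline W$, and Lemma \ref{l:lin} shows that $P-eP$ is numerically trivial. Hence
\[(eP,eP)=(P,P)=\deg\varphi\cdot c_r\,\sL^{(r)}(\pi_{F'},\tfrac12).\]

By Theorem \ref{th:fin}, $\wedge^rM_1$ is finite-dimensional with even one-dimensional cohomology. So its exterior square vanishes, and the flip of its tensor square is the identity. Taking a partial trace shows that every endomorphism $a$ of $\wedge^rM_1$ equals $\mathrm{tr}(a)\,e$.

The projector $e$ is symmetric, because ${}^t\bF=\bF^{-1}$. So $eP\times eP$ is an endomorphism of $\wedge^rM_1$, and its trace is $(eP,eP)$. This proves \eqref{main}. It also shows that a multiple of the transpose of $eP$ is a two-sided inverse of $eP$.\qed

\subsubsection{Proof of Corollary \ref{cor}}
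(1) An isotrivial surface is dominated by a product of curves. Any other is dominated by a semistable one. The motive of the latter is the sum of a twist of $M(X)$, twists of the motive of $X$, and Tate motives. Finite-dimensionality of surfaces passes to blow-ups and to images under generically finite maps. It does not depend on the coefficient field or on the finite ground field. This proves the first assertion.

The second follows by the argument of Soul\'e \cite{So}. Frobenius acts on motivic cohomology of weight $n$ by $q^n$. On the transcendental summand of $h^2(\mathcal E)$ it satisfies a polynomial whose roots have absolute value $q$. So that summand has no rational motivic cohomology in weights $n\ne1$. In weight one it contributes only to $K_0$. The other summands are summands of twists of motives of curves, whose higher $K$-groups are torsion by Harder's theorem.

(2) By Theorem \ref{th:chow}, $\Hom(\mathbf 1,\wedge^rM_1)$ is the line spanned by $eP$. It contains $e(x_1\times\dots\times x_r)$, which is nonzero because the height pairing is nondegenerate.\qed

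\begin{thebibliography}{99}
\bibitem{An} G.~Anderson, \emph{A two-dimensional analogue of Stickelberger's theorem}, in: The arithmetic of function fields, de Gruyter, 1992.
\bibitem{AK} Y.~Andr\'e and B.~Kahn, \emph{Nilpotence, radicaux et structures mono\"{\i}dales}, Rend. Sem. Mat. Univ. Padova 108 (2002).
\bibitem{Bi} P.~Bieker, \emph{A higher Gross--Zagier type formula for moduli of shtukas at deeper level}, arXiv:2607.07531.
\bibitem{BLR} N.~Boston, H.~Lenstra and K.~Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem{De} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).
\bibitem{Dr1} V.~Drinfeld, \emph{Elliptic modules}, Mat. Sb. 94 (1974).
\bibitem{Dr2} V.~Drinfeld, \emph{Cohomology of compactified moduli varieties of $F$-sheaves of rank 2}, Zap. Nauchn. Sem. LOMI 162 (1987).
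\bibitem{FYZ} T.~Feng, Z.~Yun and W.~Zhang, \emph{Higher theta series for unitary groups over function fields}, arXiv:2110.07001.
\bibitem{GH} S.~Gurevich and R.~Hadani, \emph{The geometric Weil representation}, arXiv:math/0610818.
\bibitem{HRS} T.~Hemo, T.~Richarz and J.~Scholbach, \emph{A categorical K\"unneth formula for constructible Weil sheaves}, Algebra Number Theory 18 (2024).
\bibitem{IT} N.~Imai and T.~Tsushima, \emph{Geometric construction of Heisenberg--Weil representations for finite unitary groups and Howe correspondences}, arXiv:1812.10226.
\bibitem{Ja} U.~Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. 107 (1992).
\bibitem{Ki} S.~Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005).
\bibitem{LL} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem{VL} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
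\bibitem{LZ} V.~Lafforgue and X.~Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.
\bibitem{La} E.~Lau, \emph{On degenerations of $\mathcal D$-shtukas}, Duke Math. J. 140 (2007).
\bibitem{LRS} G.~Laumon, M.~Rapoport and U.~Stuhler, \emph{$\mathcal D$-elliptic sheaves and the Langlands correspondence}, Invent. Math. 113 (1993).
\bibitem{LiW} S.~Liu and Z.~Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.
\bibitem{LoW} A.~Logan and J.~Weinstein, \emph{Higher modularity of elliptic curves over function fields}, arXiv:2211.11149.
\bibitem{Ly} S.~Lysenko, \emph{Moduli of metaplectic bundles on curves and theta-sheaves}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).
\bibitem{Qi} C.~Qiu, \emph{The Gross--Zagier--Zhang formula over function fields}, arXiv:1903.02092.
\bibitem{Se} J.-P.~Serre, \emph{Sur le nombre des points rationnels d'une courbe alg\'ebrique sur un corps fini}, C. R. Acad. Sci. Paris 296 (1983).
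\bibitem{So} C.~Soul\'e, \emph{Groupes de Chow et $K$-th\'eorie de vari\'et\'es sur un corps fini}, Math. Ann. 268 (1984).
\bibitem{Sp} M.~Spiess, \emph{Twists of Drinfeld--Stuhler modular varieties}, arXiv:math/0701566.
\bibitem{Th} T.~Thomas, \emph{The Maslov index as a quadratic space}, arXiv:math/0505561.
\bibitem{Xu} C.~Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.
\bibitem{YZ} Z.~Yun and W.~Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions (II)}, Ann. of Math. 189 (2019); arXiv:1712.08026.
\bibitem{Za} Yu.~Zarhin, \emph{Endomorphisms of abelian varieties over fields of finite characteristic}, Izv. Akad. Nauk SSSR Ser. Mat. 39 (1975).
\end{thebibliography}
\end{document}
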